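\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}
\title{Smoothness of the free boundary in the fractional Alt--Phillips problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the free boundary in the Alt--Phillips problem for $(-\Delta)^\sigma$, with potential $u^\gamma$, is $C^\infty$ outside a closed set of dimension at most $n-2$, for all $0<\sigma,\gamma<1$. Previously, flat free boundaries were known to be $C^{1,\alpha}$ for $\gamma$ close to $0$. For $\sigma\le 2/5$ we lower the dimension bound to $n-3$. We also exhibit singular minimizers.
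\end{abstract}

\section{Introduction}

This paper concerns the free boundary of non-negative local minimizers of
\[ J(u)=\frac12\int y^{1-2\sigma}|\nabla u|^2\,dx\,dy+\int_{\{y=0\}}u^\gamma\,dx, \]
where $(x,y)\in\R^n\times\R_+$ and $0<\sigma,\gamma<1$. The free boundary $F(u)$ is the boundary in $\R^n$ of $\{u(\cdot,0)>0\}$. By the extension theorem of Caffarelli and Silvestre \cite{CS}, the first term is a local form of the energy of $(-\Delta)^\sigma$. Yang \cite{Y} proved that the supremum of $u$ on a ball of radius $\rho$ about a free boundary point is comparable to $\rho^\beta$, where
\[ \beta=\frac{2\sigma}{2-\gamma}. \]
We show that outside a small set this two-sided bound becomes an exact asymptotic formula, and that the free boundary is smooth there.

\begin{thm}\label{main}
Let $n\ge1$ and $0<\sigma,\gamma<1$, and let $u$ be a minimizer in $B_1^+$. Then $F(u)$ is the disjoint union of a set $\Reg(u)$ and a relatively closed set $\Sing(u)$ with the following properties.
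\begin{enumerate}
\item[(i)] Near each point of $\Reg(u)$, the free boundary is a $C^\infty$ hypersurface of $\R^n$. On one side $u(x,0)=0$. On the other,
\[ u(x,0)=A\,d^\beta\,\bigl(1+O(d^\alpha)\bigr),\qquad d=\operatorname{dist}(x,F(u)), \]
where $A=A(\sigma,\gamma)>0$ and $\alpha=\alpha(n,\sigma,\gamma)>0$.
\item[(ii)] $\Sing(u)$ is empty if $n=1$, locally finite if $n=2$, and of Hausdorff dimension at most $n-2$ if $n\ge3$.
\item[(iii)] Suppose that $\sigma\le2/5$, or that $\sigma<1/2$ and $\gamma$ is small depending on $\sigma$. Then $\Sing(u)$ is empty if $n\le2$, locally finite if $n=3$, and of Hausdorff dimension at most $n-3$ if $n\ge4$.
\end{enumerate}
\end{thm}

A singular set has to be allowed.

\begin{thm}\label{example}
There is a minimizer with trace $c|x|^\beta$, $c>0$, in each of the following cases: $\sigma,\gamma$ are arbitrary and $n$ is large; or $n=3$ and $(\sigma,\gamma)$ is close to $(1,1)$. For the latter parameters, there is in every dimension $n\ge3$ a minimizer whose singular set has dimension $n-3$.
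\end{thm}

Thus the best dimension bound valid for all $\sigma$ and $\gamma$ is either $n-2$ or $n-3$. We expect $n-3$, but we have not been able to exclude isolated singular points for $n=2$ in the whole range of parameters.

For the classical Laplacian, regularity of flat free boundaries is due to Alt and Phillips \cite{AP}; see De Silva and Savin \cite{DS} for another proof. Smoothness was proved by Restrepo and Ros-Oton \cite{RR}, and for negative exponents by Carducci and Tortone \cite{CT}. Savin and Yu \cite{SY} showed that the radial cone is minimizing when $n\ge3$ and $\gamma$ is close to $1$; Theorem \ref{example} is a fractional counterpart of their result.

For the fractional Laplacian, the case $\gamma=0$ was introduced by Caffarelli, Roquejoffre and Sire \cite{CRS}. In that case flat free boundaries are treated in \cite{DR,DSS}, the singular set in \cite{EKPSS}, and smoothness for general $\sigma$ in \cite{BRW,L}. For $\gamma>0$, the closest earlier work is that of Wu \cite{Wu}. It contains a Weiss monotonicity formula, and $C^{1,\alpha}$ regularity of flat free boundaries under the assumption that $\gamma$ is smaller than some $\gamma_0>0$. We know of no earlier result on the regularity of $F(u)$ for the remaining values of $\gamma$.

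Our proof starts from a change of unknown. Let $U$ be the half-space solution, and write $u(x,y)=U(x_n+h(x,y),y)$. Up to a constant, $J(u)$ is then a weighted Dirichlet integral of $h$, with no term on $\{y=0\}$. The singular potential disappears, and the equation for $h$ can be linearized for every $\gamma$. This identity is an instance of the Weierstrass theory of extremal fields; see \cite{AAC,CEF} for related calibrations. Measuring flatness by the size of $h$ and improving it by compactness follows \cite{DR,DSS}. The hodograph transform is used for smoothness as in \cite{CT}, and our bootstrap is an elementary form of Bony's paralinearization \cite{B}. Part (iii) develops the method of Savin and Valdinoci \cite{SV}, in the quantitative form of \cite{CSV}.

\section{Preliminary considerations}

\subsection{Definitions and scaling}
We put
\[ a=1-2\sigma,\qquad \nu=\beta-\sigma=\beta\gamma/2\in(0,\sigma). \]
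We write $X=(x,y)$, $x=(x',x_n)$, $B_\rho^+=B_\rho\cap\{y>0\}$, $B_\rho'=B_\rho\cap\{y=0\}$, and $\partial_y^av=\lim_{y\to0}y^av_y$. Unless other dependence is indicated, constants depend only on $n,\sigma,\gamma$.

A \emph{minimizer} in $B_1^+$ is a non-negative $u\in H^1(B_1^+,y^a)$ such that $J(u)\le J(v)$ for every non-negative $v$ in this space which equals $u$ outside a compact subset of $B_1$. Competitors may therefore differ from $u$ on $B_1'$. We assume $u\not\equiv0$. The rescalings $\rho^{-\beta}u(x_0+\rho x,\rho y)$ are again minimizers. Their locally uniform limits as $\rho\to0$, for $x_0\in F(u)$, are the \emph{blow-ups} of $u$ at $x_0$.

\subsection{Some known properties}
By \cite{Y}, a minimizer is continuous up to $\{y=0\}$, positive in $\{y>0\}$, and satisfies
\[ \dv(y^a\nabla u)=0\ \text{ in }\{y>0\},\qquad \partial_y^au=\gamma u^{\gamma-1}\ \text{ on }\{u(\cdot,0)>0\}. \]
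Moreover, the rescalings about free boundary points satisfy universal H\"older bounds on compact sets, and their suprema over $B_1'$ are bounded below by a universal positive constant.

We use the following standard facts about finite energy solutions of $\dv(y^a\nabla v)=0$ in $B_1^+$. The conclusions hold in $B_{1/2}^+$.
\begin{enumerate}
\item[(E1)] If $\partial_y^av=c(x)v$ with $c$ bounded, then $v$ has a H\"older norm bounded by $C\|v\|_{L^2(B_1^+,y^a)}$, where $C$ depends on $\sup|c|$. If $v$ is bounded and $\partial_y^av$ is a smooth function of $v$, then $y^av_y$ and all $x$-derivatives of $v$ are continuous up to $\{y=0\}$, with estimates \cite{CaSi,JLX}.
\item[(E2)] If $v=0$ on $B_1'$, then $y^{-2\sigma}v$ is smooth up to $\{y=0\}$, and its derivatives are bounded by multiples of $\|v\|_{L^2(B_1^+,y^a)}$ \cite{STV1,STV2}.
\item[(E3)] If $v\ge0$, then $v\ge c\,v(0,\frac12)\,y^{2\sigma}$. This follows from the Harnack inequality and Hopf's lemma \cite{CaSi}.
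\end{enumerate}
We also need \cite[Theorem 1.1]{STV1}.
\begin{enumerate}
\item[(E4)] For any $b>-1$, a finite energy solution of $\dv(|y|^b\nabla v)=0$ which is even in $y$ is smooth, with interior estimates.
\end{enumerate}

\begin{lem}\label{vanish}
For every $M$ there is $\delta>0$ such that a minimizer with $u\le M$ in $B_1^+$ and $u\le\delta$ on $B_1'$ satisfies $u(0)=0$.
\end{lem}
\begin{proof}
Let $b=4M|x|^2+\Lambda(y^{2\sigma}-y^2)$ in $\{|x|<\frac12,\ 0<y<\frac12\}$. For large $\Lambda=\Lambda(M)$ this is a supersolution, and $b\ge M$ on the top and side of the cylinder. If $u(0)>0$, then $u-b$ has a positive maximum at a point of the bottom. There $u>0$ and $\gamma\delta^{\gamma-1}\le\partial_y^au\le2\sigma\Lambda$, which is false for small $\delta$.
\end{proof}

\subsection{The half-space solution}
The \emph{extension} of a function $v_0$ on $\R^n$ is its convolution $v$ with the Poisson kernel of $\dv(y^a\nabla\,\cdot\,)$. Where $v_0$ is smooth,
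\begin{equation}\label{dtn}
\partial_y^av(x)=\mathrm{P.V.}\!\int\bigl(v_0(z)-v_0(x)\bigr)K(x-z)\,dz=-d_\sigma(-\Delta)^\sigma v_0(x),
\end{equation}
with $K(x)=c_0|x|^{-n-2\sigma}$ and positive constants $c_0$, $d_\sigma$ \cite{CS}.

For $n=1$ and $v_0=t_+^p$, the value of \eqref{dtn} at $t=1$ is a convex function of $p\in[0,2\sigma)$. It is negative at $p=0$ and zero at $p=\sigma$, hence positive at $p=\beta$. So there is exactly one $A>0$ for which the extension $U(t,y)$ of $At_+^\beta$ satisfies $\partial_y^aU=\gamma U^{\gamma-1}$ for $t>0$.

We regard $U$ as a function of $X$ by putting $t=x_n$, and we write $(t,y)=r(\cos\theta,\sin\theta)$. The set $\{r=0\}$ is called the \emph{edge}. The derivative $U_t$ is the extension of $A\beta t_+^{\beta-1}$, so it is positive in $\{y>0\}$. For each $y>0$, the function $U(\cdot,y)$ increases from $0$ to $\infty$. Homogeneity and (E1)--(E3) give
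\begin{equation}\label{Ubounds}
U_t\simeq r^{\beta-1}(\pi-\theta)^{2\sigma},\qquad |y^aU_y|\le Cr^{\beta-2\sigma},\qquad r|U_{tt}|+y|U_{ty}|\le CU_t .
\end{equation}
The weight that governs the problem is
\begin{equation}\label{weight}
\omega=y^aU_t^2=r^{2\nu-1}m(\theta),\qquad m(\theta)\simeq\theta^a(\pi-\theta)^{1+2\sigma}.
\end{equation}
On bounded sets, \eqref{Ubounds} implies
\begin{equation}\label{dominate}
\omega\le y^a|\nabla U|^2\le C\bigl(y^a+y^{2\nu-1}\bigr).
\end{equation}
The right side does not depend on $t$, and it is integrable because $\nu>0$.

\section{The energy after a change of unknown}

For a minimizer $u$, define smooth functions $T$ and $h$ in $\{y>0\}$ by
\[ u(X)=U(T(X),y),\qquad h=T-x_n. \]
Thus $|h|\le\epsilon$ means $U(x_n-\epsilon,y)\le u\le U(x_n+\epsilon,y)$. The definition of $T$ does not single out a direction in $\R^n$, and rescaling $u$ replaces $T$ by $\rho^{-1}T(\rho X)$. Put
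\[ E(h)=\frac12\int_{B_1^+}\omega(X+h(X)e_n)\,|\nabla h|^2\,dX . \]

\begin{lem}\label{identity}
Let $u$ be a minimizer in $B_1^+$ with $h$ bounded. Then $E(h)<\infty$, and $E(h)\le E(\tilde h)$ for every bounded $\tilde h$ which is locally Lipschitz in $\{y>0\}$ and equals $h$ outside a compact subset of $B_1$.
\end{lem}
\begin{proof}
We have $\nabla u=\nabla U+U_t\nabla h$, with the derivatives of $U$ evaluated at $X+he_n$. So \eqref{dominate} gives $E(h)<\infty$. For the same reason, if $E(\tilde h)<\infty$ then $\tilde u=U(X+\tilde he_n)$ is an admissible competitor. Let
\[ \Xi_h(X)=\int_0^{h(X)}(y^aU_t\nabla U)(X+\tau e_n)\,d\tau . \]
Since $\dv(y^aU_t\nabla U)=\partial_t(\frac12y^a|\nabla U|^2)$, we have
\[ \tfrac12y^a|\nabla u|^2=\tfrac12\omega(X+he_n)|\nabla h|^2+\tfrac12y^a|\nabla U(X)|^2+\dv\Xi_h . \]
Subtract this from the same identity for $\tilde h$ and integrate over $\{y>\delta\}$. The boundary term is
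\[ -\int_{\{y=\delta\}}\bigl[\Theta(x_n+\tilde h,\delta)-\Theta(x_n+h,\delta)\bigr]dx,\qquad \Theta(t,y)=\int_0^ty^aU_tU_y\,dt'. \]
By \eqref{Ubounds}, the integrand defining $\Theta$ is bounded by $C(1+|t'|^{2\nu-1})$ on bounded sets. As $y\to0$ it tends to $\partial_t(U^\gamma)(t',0)$ for $t'\ne0$. Hence $\Theta(t,\delta)-U(t,\delta)^\gamma\to0$ locally uniformly in $t$, and the boundary term tends to $-\int_{B_1'}(\tilde u^\gamma-u^\gamma)$. This proves $J(\tilde u)-J(u)=E(\tilde h)-E(h)$.
\end{proof}

\begin{lem}\label{cacc}
Let $u$ be a minimizer with $|h|\le\epsilon\le1$ in $B_1^+$. Then
\begin{equation}\label{energy}
\int_{B_{3/4}^+}\omega(X+he_n)|\nabla h|^2\le C\epsilon^2 ,
\end{equation}
and for every Lipschitz $\psi$ with compact support in $B_1$,
\begin{equation}\label{firstvar}
\int_{B_1^+}\omega(X+he_n)\Bigl[(1+h_n)\nabla h\cdot\nabla\psi-\tfrac12|\nabla h|^2\psi_n\Bigr]=0 .
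\end{equation}
\end{lem}
Here and below the subscript $n$ on a function denotes its derivative in the direction $e_n$.
\begin{proof}
Let $0\le\zeta\le1$ be smooth, equal to $0$ in $B_{3/4}$ and to $1$ outside $B_{7/8}$. Comparing $h$ with $\max(-\epsilon\zeta,\min(h,\epsilon\zeta))$ and using \eqref{dominate} gives \eqref{energy}.

Next, for small $\delta$, define $h^\delta$ by $h^\delta(X-\delta\psi(X)e_n)=h(X)+\delta\psi(X)$. A change of variables gives
\[ E(h^\delta)=\frac12\int\omega(X+he_n)\Bigl[(1-\delta\psi_n)|\nabla h|^2+2\delta(1+h_n)\nabla h\cdot\nabla\psi+\frac{\delta^2(1+h_n)^2|\nabla\psi|^2}{1-\delta\psi_n}\Bigr]. \]
Differentiating at $\delta=0$ gives \eqref{firstvar}.
\end{proof}

We next construct barriers near the edge. For $p\in\R^{n+1}$ with $|p|\le\frac12$, let
\[ \cA(p)=\frac{p}{1-p\cdot e_n}+\frac{|p|^2}{2(1-p\cdot e_n)^2}\,e_n=p+O(|p|^2). \]

\begin{lem}\label{barrier}
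Given $\Lambda\ge1$, the following holds if $\delta$ is small depending on $\Lambda$, and $\epsilon$ is small depending on $\Lambda$ and $\delta$. Let $|x_0'|\le\frac12$ and $|c|\le2$, and put
\[ D=\{|x'-x_0'|<\tfrac1{16},\ r<\delta,\ y>0\},\qquad \phi=\epsilon\bigl(c-\Lambda|x'-x_0'|^2+r\bigr). \]
Define $\varphi$ by $\varphi(X)=\phi(X+\varphi(X)e_n)$, so that $\varphi=\phi+O(\epsilon^2)$. If $u$ is a minimizer with $|h|\le\epsilon$ in $B_1^+$ and $h\ge\varphi$ on $\partial D\cap\{y>0\}$, then $h\ge\varphi$ in $D$. With $-\phi$ in place of $\phi$, the same holds with the last two inequalities reversed.
\end{lem}
\begin{proof}
Constants in this proof may depend on $\Lambda$. We have $|\nabla\phi|\le C\epsilon$, $|D^2\phi|\le C\epsilon/r$ and $|\phi_y|\le\epsilon y/r$. The $y$-component of $\cA(\nabla\phi)-\nabla\phi$ is therefore $O(\epsilon^2y/r)$. By \eqref{Ubounds} and \eqref{weight},
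\[ \Sigma:=\dv\bigl(\omega\cA(\nabla\phi)\bigr)=\epsilon\omega\Bigl(\frac{2\nu}{r}-2(n-1)\Lambda\Bigr)+O\Bigl(\frac{\epsilon^2\omega}{r}\Bigr)>0\qquad\text{for }r<2\delta . \]

Let $q=\nabla\phi/(1-\phi_n)$. Then $\cA(\nabla\phi)=q+\frac12|q|^2e_n$ and $\nabla\varphi(X)=q(X+\varphi e_n)$. With $\Pi_h(X)=\int_0^{h(X)}(\omega q)(X+\tau e_n)\,d\tau$, we have
\[ \tfrac12\omega|\nabla h|^2=\tfrac12\omega|\nabla h-q|^2-\int_0^{h}\Sigma(X+\tau e_n)\,d\tau-\tfrac12(\omega|q|^2)(X)+\dv\Pi_h , \]
where $\omega$ and $q$ in the first two terms are evaluated at $X+he_n$.

Let $\tilde h=\max(h,\varphi)$ in $D$ and $\tilde h=h$ elsewhere. Subtract the identities for $\tilde h$ and $h$ and integrate. The flux of $\Pi_{\tilde h}-\Pi_h$ through the plane at height $y$ is $O\bigl((y^{1+a}+y^{2\nu})|\log y|\bigr)$, by \eqref{dominate} and the bound on $\phi_y$. It tends to zero with $y$, and so
\[ E(\tilde h)-E(h)\le-\int_D\int_h^{\tilde h}\Sigma(X+\tau e_n)\,d\tau\,dX . \]
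Lemma \ref{identity} forces $\tilde h=h$. For $-\phi$ the sign of $\Sigma$ is reversed, and we use the minimum in place of the maximum.
\end{proof}

\section{Flat free boundaries are $C^{1,\alpha}$}

The goal of this section is the following theorem.

\begin{thm}\label{flat}
There are $\epsilon_0,\alpha>0$ with the following property. Let $u$ be a minimizer with $|u-U|\le\epsilon_0$ in $B_1^+$. Then near each $x_0\in F(u)\cap B_{1/8}'$, the function $T$ is $C^{1,\alpha}$ up to $\{y=0\}$. Moreover $T(x_0,0)=0$ and $\nabla T(x_0,0)=(e(x_0),0)$ for a unit vector $e(x_0)\in\R^n$.
\end{thm}

We use three lemmas. The first is routine, and its proof is in Appendix \ref{appA}.

\begin{lem}[Estimates away from the edge]\label{away}
Let $\delta>0$. If $|h|\le\epsilon$ in $B_1^+$ and $\epsilon$ is small depending on $\delta$, then in $B_{1-\delta}^+\cap\{r>\delta\}$ a H\"older norm of $h/\epsilon$ and the $C^{1,1}$ norm of $h$ are bounded by $C(\delta)$.
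\end{lem}

\begin{lem}[Closeness implies flatness]\label{initial}
If minimizers $u_k$ converge to $U$ uniformly in $B_1^+$, then $h_k\to0$ uniformly in $B_{1/2}^+$.
\end{lem}

\begin{lem}[Improvement of flatness]\label{improve}
There are $\rho,\epsilon_1\in(0,\frac12)$ such that if $u$ is a minimizer, $0\in F(u)$ and $|T-x_n|\le\epsilon\le\epsilon_1$ in $B_1^+$, then
\[ |T-x\cdot e|\le\tfrac12\epsilon\rho\quad\text{in }B_\rho^+ \]
for a unit vector $e$ with $|e-e_n|\le C\epsilon$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{flat}]
By Lemma \ref{initial} we may assume $|h|\le\epsilon$ in $B_{1/2}^+$, with $\epsilon$ as small as we wish. At $x_0\in F(u)\cap B_{1/4}'$ we have $|x_0\cdot e_n|\le\epsilon$, so Lemma \ref{improve} can be iterated about $x_0$. This gives $\alpha_1\in(0,1)$ and a unit vector $e(x_0)$ with
\begin{equation}\label{pointwise}
|T(X)-(x-x_0)\cdot e(x_0)|\le C\epsilon|X-(x_0,0)|^{1+\alpha_1}\quad\text{in }B_{1/4}^+(x_0).
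\end{equation}
Comparing \eqref{pointwise} at two points shows that $e$ is $C^{\alpha_1}$ on $F(u)\cap B'_{1/4}$.

Let $X$ be at a small distance $d$ from $F(u)\cap B'_{1/4}$, attained at $x_0\in B'_{3/16}$. By \eqref{pointwise}, each point of $\{(x-x_0)\cdot e(x_0)=0,\ y=0\}\cap B_{2d}(x_0)$ is within $C\epsilon d$ of $F(u)$. So $X$ is at distance at least $d/2$ from this set. We rotate, rescale by $2d$, and apply Lemma \ref{away}. The result is $|D^2T|\le C/d$ in $B_{d/4}(X)\cap\{y>0\}$. Interpolation with \eqref{pointwise} gives
\[ |\nabla T(X)-(e(x_0),0)|\le Cd^{\alpha_1/2}. \]
To estimate $\nabla T(X)-\nabla T(Y)$, use the bound on $D^2T$ if $|X-Y|\le d^2$. Otherwise use the last inequality at both points, together with the H\"older continuity of $e$. This gives $\nabla T\in C^{\alpha_1/4}$.
\end{proof}

\subsection{Closeness implies flatness: Proof of Lemma \ref{initial}}
Suppose that $X_k\to X_*\in\overline{B_{1/2}^+}$ and that, for some fixed $\epsilon>0$,
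\[ u_k(X_k)\ge U(X_k+\epsilon e_n)\qquad\text{or}\qquad u_k(X_k)\le U(X_k-\epsilon e_n). \]
Uniform convergence excludes this unless $y_*=0$ and $X_*\cdot e_n\le0$.

If $X_*\cdot e_n<0$, Lemma \ref{vanish} shows that $u_k(\cdot,0)$ vanishes in a fixed neighborhood of $X_*$ for large $k$. By (E2), $y^{-2\sigma}(u_k-U)\to0$ uniformly near $X_*$. This is a contradiction, because $U_t\ge cy^{2\sigma}$ on bounded sets.

If $X_*$ is on the edge, the first alternative is excluded by $U(\epsilon,0)>0$. Near $X_*$ we have $U(X-\epsilon e_n)\le C(\epsilon)y^{2\sigma}$. On the other hand, for fixed $\rho$ and large $k$, (E3) gives $u_k\ge c\rho^{\beta-2\sigma}y^{2\sigma}$ in $B_\rho^+(X_*)$. Since $\beta<2\sigma$, a small $\rho$ excludes the second alternative. \qed

\subsection{The linearized problem}
Away from the edge, the linearization at $U$ is
\begin{equation}\label{jacobi}
\begin{gathered}
\dv(y^a\nabla v)=0\ \text{ in }\{y>0\},\\
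v=0\ \text{ on }\{y=0,\ t<0\},\qquad \partial_y^av=\gamma(\gamma-1)U^{\gamma-2}v\ \text{ on }\{y=0,\ t>0\}.
\end{gathered}
\end{equation}
The condition at the edge is contained in the weak formulation below, where the test functions are not required to vanish on $\{y=0\}$. Put $\mu_*=1+2\sigma-\beta\in(1,2)$, and fix $\mu\in(1,\mu_*)$.

\begin{lem}\label{linear}
Let $|w|\le1$ in $B_{3/4}^+$, and suppose that $U_tw$ solves \eqref{jacobi} away from the edge. Assume that $\int\omega|\nabla w|^2<\infty$, and that
\begin{equation}\label{weak}
\int_{B_{3/4}^+}\omega\,\nabla w\cdot\nabla\psi=0
\end{equation}
for all Lipschitz $\psi$ with compact support in $B_{3/4}$. Then there is $w_0(x')$ with $\|w_0\|_{C^2}\le C$ such that
\[ |w-w_0(x')|\le Cr^\mu\qquad\text{for }|x'|\le\tfrac9{16},\ r\le\tfrac1{32}. \]
\end{lem}
\begin{proof}
We have $\omega\,dX=r^{2\nu}m(\theta)\,dx'\,dr\,d\theta$, and we expand $w$ in the angular variable. Multiplying $m$ by a constant, we may assume $\int m=1$.

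\emph{Step 1: the angular spectrum.} Let $H^1(m)$ be the space of functions $f$ on $(0,\pi)$ with $f,f'\in L^2(m)$. For $b>-1$, Hardy's inequality gives
\[ \int_0^\delta\theta^b|f-f(\delta)|^2\le C\delta^2\int_0^\delta\theta^b|f'|^2 . \]
By \eqref{weight} this applies at both endpoints. It follows that Lipschitz functions are dense in $H^1(m)$ and that $H^1(m)$ embeds compactly in $L^2(m)$. So the form $\int m f'^2$ has orthonormal eigenfunctions $f_0=1,f_1,\dots$, with eigenvalues $0<\lambda_1\le\lambda_2\le\dots$. We claim that
\[ \lambda_1\ge\lambda_*:=\mu_*(\mu_*+2\nu-1). \]

The quotient $y^{2\sigma}/U_t=r^{\mu_*}Y(\theta)$ solves $\dv(\omega\nabla\,\cdot\,)=0$ in $\{y>0\}$. Hence $-(mY')'=\lambda_*mY$. By (E2), $Y$ is smooth and positive on $(0,\pi]$, while $m(\pi)=0$. For Lipschitz $f$ vanishing on an interval $(0,\theta_0]$, integration by parts therefore gives
\[ \int m\,(f'^2-\lambda_*f^2)=\int mY^2\bigl((f/Y)'\bigr)^2\ge0 . \]
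By density the inequality holds for all $f\in H^1(m)$ vanishing on $(0,\theta_0]$. Since $f_1$ has mean zero, it has a zero $\theta_0\in(0,\pi)$. Taking $f=f_1\chi_{(\theta_0,\pi)}$ proves the claim.

\emph{Step 2: the mean.} Let $\bar w(x',r)=\int wm\,d\theta$. Taking $\psi=\psi(x',r)$ in \eqref{weak} shows that the even extension of $\bar w$ in $r$ is a finite energy solution of $\dv(|r|^{2\nu}\nabla\bar w)=0$. By (E4), $w_0=\bar w(\cdot,0)$ is bounded in $C^2$, and $|\bar w-w_0|\le Cr^2$.

\emph{Step 3: the other modes.} For $j\ge1$ let $w_j=\int wf_jm\,d\theta$. Testing \eqref{weak} with $\zeta(x',r)f_j(\theta)$, where $\zeta$ vanishes near $r=0$, gives
\[ \Delta_{x'}w_j+\partial_r^2w_j+\frac{2\nu}r\partial_rw_j=\frac{\lambda_j}{r^2}w_j\qquad\text{for }r>0 . \]
Consequently $\Phi_N=(w_1^2+\dots+w_N^2)^{1/2}\le1$ satisfies $\mathcal M\Phi_N\ge0$ wherever it is positive, where
\[ \mathcal M=\Delta_{x'}+\partial_r^2+\frac{2\nu}r\partial_r-\frac{\lambda_*}{r^2}. \]
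We have $\mathcal Mr^\mu=-cr^{\mu-2}$ with $c>0$, and $\mathcal Mr^{-\kappa}\le0$ for a small $\kappa>0$. For $|x_0'|\le\frac58$, compare $\Phi_N$ in $\{|x'-x_0'|<\frac1{16},\ 0<r<\frac1{16}\}$ with the supersolution
\[ 256|x'-x_0'|^2+Cr^\mu+\delta r^{-\kappa}, \]
where $C$ is large. Letting $\delta\to0$ and $N\to\infty$, we obtain $\|w-\bar w\|_{L^2(m)}\le Cr^\mu$ at $x'=x_0'$.

\emph{Step 4: the pointwise bound.} Fix $|x_0'|\le\frac9{16}$ and $r_0\le\frac1{32}$. Let $\ell(x')$ be the first order Taylor polynomial of $w_0$ at $x_0'$. By Steps 2 and 3, the $\omega$-average of $|w-\ell|^2$ over $\{|x'-x_0'|<r_0,\ r_0/2<r<2r_0\}$ is at most $Cr_0^{2\mu}$. The function $U_t(w-\ell)$ solves the scale invariant problem \eqref{jacobi}. So (E1), (E2) and interior estimates give $|w-\ell|\le Cr_0^\mu$ on $\{x'=x_0',\ r=r_0\}$.
\end{proof}

\subsection{Improvement of flatness: Proof of Lemma \ref{improve}}
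Let $u_k$ be minimizers with $0\in F(u_k)$ and $|h_k|\le\epsilon_k\to0$ in $B_1^+$. It suffices to prove the conclusion along a subsequence, with a universal $\rho$.

\emph{Step 1: the limit equation.} By Lemma \ref{away}, we may assume that $w_k=h_k/\epsilon_k$ converges to a function $w$, uniformly on each set $B_{1-\delta}^+\cap\{r>\delta\}$. Then $(u_k-U)/\epsilon_k\to U_tw$, and this limit solves \eqref{jacobi} away from the edge.

Put $\omega_k=\omega(X+h_ke_n)$. By \eqref{dominate} and dominated convergence, $\sqrt{\omega_k}\to\sqrt\omega$ in $L^2(B_1^+)$. By \eqref{energy}, $\sqrt{\omega_k}\,\nabla w_k$ is bounded in $L^2(B_{3/4}^+)$, and its weak limit is $\sqrt\omega\,\nabla w$. The terms of \eqref{firstvar} that are quadratic in $\nabla h_k$ are $O(\epsilon_k^2)$. Dividing \eqref{firstvar} by $\epsilon_k$ and passing to the limit therefore gives \eqref{weak}. So Lemma \ref{linear} applies to $w$.

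\emph{Step 2: uniform convergence up to the edge.} Fix $\eta\in(0,\frac13)$. Choose $\Lambda\ge1024$ such that
\[ |w_0(x')-w_0(x_0')|\le\eta+\Lambda|x'-x_0'|^2 \]
for $|x'|,|x_0'|\le\frac9{16}$. Then choose $\delta\le\eta/2$ so small that Lemma \ref{barrier} applies and $|w-w_0|\le\eta/2$ for $r\le\delta$.

For $|x_0'|\le\frac12$, use the barrier of Lemma \ref{barrier} with $\epsilon=\epsilon_k$ and $c=w_0(x_0')-3\eta$. For large $k$, it lies below $h_k$ on the part $\{r=\delta\}$ of $\partial D$, by the uniform convergence there. It also lies below $h_k$ on the part $\{|x'-x_0'|=\frac1{16}\}$, where it is less than $-\epsilon_k$. Hence
\[ w_k\ge w_0(x_0')-4\eta\qquad\text{on }\{x'=x_0',\ r<\delta\} \]
for all large $k$, uniformly in $x_0'$. The upper barrier gives $w_k\le w_0(x_0')+4\eta$ in the same way. Thus $w_k\to w$ uniformly in $B_{1/2}^+$.

\emph{Step 3: conclusion.} Since $0\in F(u_k)$, there are points of $\{y>0\}$ tending to $0$ at which $T_k>0$. Along them $u_k\to0$, so $T_k\to0$ and $h_k\to0$. By Step 2, $w_0(0)=0$. With $p=(\nabla w_0(0),0)\in\R^n$, Lemma \ref{linear} now gives
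\[ |T_k-x\cdot(e_n+\epsilon_kp)|\le\epsilon_k\bigl(C\rho^\mu+o(1)\bigr)\quad\text{in }B_\rho^+ . \]
Normalizing $e_n+\epsilon_kp$ changes it by $O(\epsilon_k^2)$. Since $\mu>1$, we may fix $\rho\le\frac1{32}$ with $C\rho^\mu\le\rho/4$, and the lemma follows. \qed

\section{Smoothness of the regular set}

Let $\Reg(u)$ be the set of free boundary points at which some blow-up is a rotation of $U$, and let $\Sing(u)=F(u)\setminus\Reg(u)$. Theorem \ref{flat} applies, after rotation and rescaling, at each point of $\Reg(u)$. Near such a point $u(x,0)=AT(x,0)_+^\beta$, the free boundary is $\{T(\cdot,0)=0\}$, and $|\nabla_xT|=1$ on it. It follows that $\Reg(u)$ is open in $F(u)$ and that the asymptotic formula of Theorem \ref{main}(i) holds. To finish the proof of part (i), we show the following.

\begin{prop}\label{smooth}
$\Reg(u)$ is a $C^\infty$ hypersurface.
\end{prop}
\begin{proof}
We may assume that $n\ge2$, $0\in\Reg(u)$ and $e(0)=e_n$. Then $h\in C^{1,\alpha}$ and $\nabla h(0)=0$. Near the origin we use the coordinates $Z=X+h(X)e_n=(x',t,y)$, and we put $\varphi(Z)=h(X)$ and $g=\nabla\varphi\in C^\alpha$. The free boundary is the graph $x_n=-\varphi(x',0,0)$, and \eqref{firstvar} becomes
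\begin{equation}\label{hodo}
\int\omega(Z)\,\cA(g)\cdot\nabla\psi\,dZ=0 .
\end{equation}
The weight does not depend on $x'$. Also $D\cA(g)$ is close to the identity near the origin.

Below, $\partial^j$ denotes derivatives of order $j$ in $x'$. The norm $\|\cdot\|$ is that of $L^2(\omega)$ on a small half-ball about the origin, which may shrink finitely many times.

Fix $M\ge1$ and an integer $k>(M+1)(M/\alpha+1)$. Constants may now depend on $M$ and $u$. Let $S_\rho$ be convolution in $x'$, at scale $\rho$, with a smooth kernel supported in the unit ball, with integral $1$ and vanishing moments of orders $1,\dots,k-1$. Let $Q_\rho=I-S_\rho$. By Taylor's formula, for $1\le j\le k$, the quantity $|Q_\rho f(Z)|$ is at most $C\rho^j$ times an average of $|\partial^jf|$ over $x'$-translates of length at most $\rho$. Consider the statement
\[ (\mathrm H_s)\qquad \|Q_\rho g\|\le C\rho^s\quad\text{for all small }\rho . \]
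It holds for $s=\alpha$. We show that $(\mathrm H_s)$ implies $(\mathrm H_{s+\alpha})$ for $s\le M$.

Write $b=S_\rho g$ and $q=Q_\rho g$. H\"older continuity gives $|q|\le C\rho^\alpha$ and $|\partial^jb|\le C\rho^{\alpha-j}$ for $j\ge1$. From $(\mathrm H_s)$ and the identity
\begin{equation}\label{dyadic}
S_\rho-S_{2\rho}=S_\rho Q_{2\rho}-S_{2\rho}Q_\rho
\end{equation}
we get $\|\partial^j(S_\rho-S_{2\rho})g\|\le C\rho^{s-j}$. Summing over dyadic scales gives $\|\partial^jb\|\le C\rho^{s-j}$ for $j>s$. Consequently
\begin{equation}\label{lower}
\|Q_\rho\varphi\|\le\|Q_\rho Q_\rho\varphi\|+\|Q_\rho S_\rho\varphi\|\le C\rho\|q\|+C\rho^k\|\partial^{k-1}b\|\le C\rho^{s+1}.
\end{equation}

We claim that $R=Q_\rho[\cA(g)]-D\cA(g)\,q$ satisfies $\|R\|\le C\rho^{s+\alpha}$. For a fixed $Z$, let $\tilde\cA(p)=\cA(p)-D\cA(g(Z))p$, so that $R(Z)=Q_\rho[\tilde\cA(g)](Z)$. At points within distance $\rho$ of $Z$, we have $|D\tilde\cA|\le C\rho^\alpha$ on the segment from $b$ to $g$. Replacing $\tilde\cA(g)$ by $\tilde\cA(b)$ thus produces an error of norm at most $C\rho^\alpha\|q\|\le C\rho^{s+\alpha}$. Next, $|Q_\rho[\tilde\cA(b)](Z)|$ is bounded by an average of translates of
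\[ C\rho^k\Bigl(\rho^\alpha|\partial^kb|+\sum_{l\ge2}\ \sum_{j_1+\dots+j_l=k}|\partial^{j_1}b|\cdots|\partial^{j_l}b|\Bigr),\qquad j_i\ge1 . \]
The first term has norm at most $C\rho^{s+\alpha}$. If $l\ge M/\alpha+1$, the uniform bounds show that $\rho^k$ times the product is at most $C\rho^{l\alpha}\le C\rho^{s+\alpha}$. For smaller $l$, some $j_i$ exceeds $M$. We estimate that factor in $L^2(\omega)$ and the others uniformly, which gives $C\rho^{s+(l-1)\alpha}$. This proves the claim.

By \eqref{hodo} and translation invariance in $x'$,
\[ \int\omega\,\bigl(D\cA(g)\,q+R\bigr)\cdot\nabla\psi=0 . \]
Take $\psi=\zeta^2Q_\rho\varphi$ with a cutoff $\zeta$. Since $\nabla Q_\rho\varphi=q$, we obtain $\|\zeta q\|\le C\|Q_\rho\varphi\|+C\|R\|\le C\rho^{s+\alpha}$. This is $(\mathrm H_{s+\alpha})$.

After finitely many steps we have $(\mathrm H_M)$, and then $\|Q_\rho\varphi\|\le C\rho^M$ by \eqref{lower}. The functions $Q_\rho\varphi$ are uniformly Lipschitz. A half-ball of radius $\tau\le1$ centered on the edge has $\omega$-measure $c\tau^{n+2\nu}\ge c\tau^{n+2}$. It follows that $|Q_\rho\varphi|\le C\rho^{2M/(n+4)}$ on the edge. Using \eqref{dyadic} once more, now in the uniform norm, we conclude that $\varphi(\cdot,0,0)$ is $C^j$ near $0$ for all $j<2M/(n+4)$. Both $M$ and the regular point were arbitrary.
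\end{proof}

\section{The singular set}

A \emph{cone} is a minimizer in the whole half-space which is homogeneous of degree $\beta$ and has $0$ as a free boundary point. Parts (ii) and (iii) of Theorem \ref{main} follow from the next three statements.

\begin{prop}\label{reduce}
Suppose that in dimensions $n\le n_0$ every cone is a rotation of $U$. Then $\Sing(u)$ is empty if $n\le n_0$, locally finite if $n=n_0+1$, and of dimension at most $n-n_0-1$ for larger $n$.
\end{prop}

\begin{prop}\label{oned}
For $n=1$, every cone is $U(\pm x,y)$.
\end{prop}

\begin{prop}\label{twod}
For $n=2$ and $\sigma,\gamma$ as in Theorem \ref{main}(iii), every cone is a rotation of $U$.
\end{prop}

\subsection{Dimension reduction: Proof of Proposition \ref{reduce}}
We check the hypotheses of Federer's argument, which is carried out for free boundary problems in \cite{W} and \cite[Appendix A]{FY}.

\emph{Compactness.} Let $u_k$ be rescalings of minimizers about free boundary points. By \cite{Y} and the Caccioppoli inequality, a subsequence converges to some $u$, locally uniformly and weakly in $H^1_{\rm loc}(y^a)$. Let $v$ be a competitor for $u$, and let $\zeta$ be a cutoff equal to $1$ on the support of $v-u$. Comparing $u_k$ with $\zeta v+(1-\zeta)u_k$ gives
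\[ \limsup_k\frac12\int\zeta y^a|\nabla u_k|^2\le\frac12\int\zeta y^a|\nabla v|^2+\int_{\{y=0\}}(v^\gamma-u^\gamma). \]
So $u$ is a minimizer. The choice $v=u$ shows that the convergence is strong.

\emph{Limits of singular points.} By nondegeneracy, limits of free boundary points are free boundary points. By Theorem \ref{flat}, limits of singular points are singular.

\emph{Blow-ups are cones.} We recall the Weiss formula; see \cite{W} and \cite[Theorem 3.1]{Wu}. Let $u_\rho$ be the rescaling about a free boundary point. Let $z_\rho$ be the $\beta$-homogeneous function with the same values on the hemisphere $S^+=\partial B_1\cap\{y>0\}$. Take energies in $B_1^+$, and put $W(\rho)=J(u_\rho)-\frac\beta2\int_{S^+}y^au_\rho^2$. Then
\[ \rho W'(\rho)=(n+2\nu)\bigl(J(z_\rho)-J(u_\rho)\bigr)+\frac12\int_{S^+}y^a(X\cdot\nabla u_\rho-\beta u_\rho)^2 , \]
and both terms are non-negative. By strong convergence, $W$ is constant for a blow-up. So the blow-up is homogeneous.

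\emph{Splitting.} A blow-up of a cone at a free boundary point $x_0\ne0$ is invariant in the direction $x_0$. Using competitors in long cylinders shows that its cross-section is a cone in dimension $n-1$.

Federer's argument now gives the proposition. \qed

\subsection{Cones in one dimension: Proof of Proposition \ref{oned}}
We begin with some remarks that hold in every dimension. A cone is the extension of its trace. Indeed, the difference has zero trace and degree $\beta$. By (E2) it is $O(y^{2\sigma}|X|^{\beta-2\sigma})$, and comparison with $\pm\delta y^{2\sigma}$ in large balls shows that it vanishes.

Let $u$ solve $\dv(y^a\nabla u)=0$ in the half-space and have locally finite energy. For compactly supported $\phi\in H^\sigma(\R^n)$ with $u+\phi\ge0$, the infimum of $J(v)-J(u)$ over competitors with trace $u+\phi$ is
\begin{equation}\label{G}
G(\phi)=\ell(\phi)+\frac12\cE(\phi)+\int_{\R^n}\bigl((u+\phi)^\gamma-u^\gamma\bigr).
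\end{equation}
Here
\[ \cE(\phi)=\frac12\iint(\phi(x)-\phi(z))^2K(x-z)\,dx\,dz \]
is the energy of the extension of $\phi$. The linear term is $\ell(\phi)=\int y^a\nabla u\cdot\nabla\Phi$, for any compactly supported $\Phi$ with trace $\phi$. Thus $u$ is a minimizer exactly when $G\ge0$.

Suppose that $u$ is $\beta$-homogeneous, has positive trace for $x\ne0$, and satisfies the Euler--Lagrange equation there. Then $|y^au_y|\le C|X|^{\beta-2\sigma}$ with $\beta-2\sigma>-1$, and so
\begin{equation}\label{ell}
\ell(\phi)=-\int\gamma u^{\gamma-1}\phi .
\end{equation}

Let $f(t)=\Gamma(t+\sigma)/\Gamma(t)$, which is increasing for $t>0$. The classical formula for the fractional Laplacian of a power reads
\begin{equation}\label{power}
(-\Delta)^\sigma|x|^\beta=-\frac{\kappa_n}{1-\gamma}|x|^{\beta-2\sigma},\qquad \kappa_n=4^\sigma f\Bigl(1-\frac\beta2\Bigr)f\Bigl(\frac{n+\beta}2-\sigma\Bigr).
\end{equation}
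For $n>2\sigma$, the Hardy inequality of Herbst \cite{H} is
\begin{equation}\label{hardy}
\cE(\phi)\ge d_\sigma H_n\int\frac{\phi^2}{|x|^{2\sigma}},\qquad H_n=4^\sigma f\Bigl(\frac{n-2\sigma}4\Bigr)^2 .
\end{equation}
The constant is sharp, also among non-negative radial test functions.

Now let $n=1$, so that the trace of a cone is $A_+x_+^\beta+A_-x_-^\beta$. If one coefficient vanishes, the equation forces the other to equal $A$. Suppose that both are positive. For $0\le\phi\in C_c^\infty(\R)$, divide $G(\delta\phi)\ge0$ by $\delta^2$. By \eqref{ell}, the concavity of $u^\gamma$ and Fatou's lemma,
\begin{equation}\label{stab}
\cE(\phi)\ge\gamma(1-\gamma)\int u^{\gamma-2}\phi^2 .
\end{equation}
Since $u^{\gamma-2}\simeq|x|^{-2\sigma}$, this is impossible if $\sigma\ge\frac12$ and $\phi(0)>0$.

Let $\sigma<\frac12$. By \eqref{dtn}, the equations at $x=\pm1$ have the form $\gamma A_\pm^{\gamma-2}=c_1+c_2A_\mp/A_\pm$ with $c_2>0$. By \eqref{power}, $c_1+c_2=d_\sigma\kappa_1/(1-\gamma)$. Hence
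\[ \tfrac12\gamma(1-\gamma)\bigl(A_+^{\gamma-2}+A_-^{\gamma-2}\bigr)\ge d_\sigma\kappa_1 . \]
Even test functions in \eqref{stab} now give $\kappa_1\le H_1$. But both $1-\frac\beta2$ and $\frac{1+\beta}2-\sigma$ exceed $\frac{1-2\sigma}4$, so $\kappa_1>H_1$. This is a contradiction. \qed

\subsection{Cones in two dimensions: Proof of Proposition \ref{twod}}
Let $u$ be a cone, with $n=2$ and $\sigma<\frac12$. By splitting and Proposition \ref{oned}, its free boundary is regular away from the origin. So the trace of $u$ is in $W^{1,1}_{\rm loc}$. For a unit vector $e\in\R^2$, the derivative $u_e$ is the extension of $|x|^{\beta-1}\phi(\theta)$ with $\phi\in L^1(S^1)$; in this subsection $\theta$ is the polar angle in $\R^2$. The integral of $\phi$ depends linearly on $e$, so we may choose $e$ with
\[ \int\phi^+=\int\phi^-=:\mathfrak m . \]
It suffices to show that $\mathfrak m=0$, since then $u_e\equiv0$ and Proposition \ref{oned} applies.

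Let $\eta\ge0$ be smooth with compact support, and define $u^\delta(X+\delta\eta(X)e)=u(X)$. A change of variables gives
\[ J(u^\delta)+J(u^{-\delta})-2J(u)=\delta^2\int y^au_e^2|\nabla\eta|^2+O(\delta^3). \]
Let $\phi_1,\phi_2$ be the traces of $u^{\pm\delta}-u$. The left side is at least $G(\phi_1)+G(\phi_2)$. By \eqref{G},
\begin{multline*}
G(\phi_1)+G(\phi_2)=G(\max(\phi_1,\phi_2))+G(\min(\phi_1,\phi_2))\\
+\iint(\phi_1-\phi_2)^+(x)\,(\phi_1-\phi_2)^-(z)\,K(x-z)\,dx\,dz .
\end{multline*}
We have $G\ge0$, and $(\phi_1-\phi_2)/\delta\to-2\eta u_e$ almost everywhere. So Fatou's lemma gives
\begin{equation}\label{SV}
4\iint(\eta u_e)^+(x)\,(\eta u_e)^-(z)\,K(x-z)\,dx\,dz\le\int y^au_e^2|\nabla\eta|^2 .
\end{equation}

For $|\mu|<1+\sigma$, introduce the kernels
\begin{equation}\label{kernels}
\cK_\mu(\theta)=\int_\R\frac{\cosh(\mu\tau)\,d\tau}{(2\cosh\tau-2\cos\theta)^{1+\sigma}},\qquad
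\cN(\theta)=\frac\nu2\int_\R\frac{\tau\sinh(\nu\tau)\,d\tau}{(2\cosh\tau-2\cos\theta)^{1+\sigma}} .
\end{equation}
They decrease on $(0,\pi]$, and $\cN$ is bounded because $\sigma<\frac12$. In \eqref{SV} take $\eta=|X|^{-\nu}\chi(N^{-1}\log|X|)$, with $0\le\chi\in C_c^\infty(\R)$ and $\int\chi^2=1$. Pass to logarithmic polar coordinates, divide by $N$, and let $N\to\infty$. By Fatou's lemma,
\begin{equation}\label{sphere}
4c_0\iint\phi^+(\theta)\phi^-(\theta')\,\cK_0(\theta-\theta')\le\nu^2\int_{S^+}y^au_e^2 .
\end{equation}

To compute the right side, suppose first that $\phi$ is smooth, and let $v_\mu$ be the extension of $|x|^{\sigma-1+\mu}\phi$. On the hemisphere,
\[ -\dv_S(y^a\nabla_Sv_\mu)=\bigl(\mu^2-(1-\sigma)^2\bigr)y^av_\mu . \]
Green's identity and \eqref{dtn} give
\[ (\mu^2-\nu^2)\int_{S^+}y^av_\mu v_\nu=\int_{S^1}\phi\,(\partial_y^av_\mu-\partial_y^av_\nu)=c_0\iint\phi(\theta)\phi(\theta')\,(\cK_\mu-\cK_\nu)(\theta-\theta'). \]
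Dividing by $\mu-\nu$ and letting $\mu\to\nu$, we find
\[ \nu^2\int_{S^+}y^av_\nu^2=c_0\iint\phi(\theta)\phi(\theta')\,\cN(\theta-\theta') . \]
Since $\cN$ is bounded, this extends by density to $\phi\in L^1$. For our $\phi$ we have $v_\nu=u_e$. Expanding $\phi=\phi^+-\phi^-$ in \eqref{sphere}, we obtain
\[ 4\,\cK_0(\pi)\,\mathfrak m^2\le2\bigl(\cN(0)-\cN(\pi)\bigr)\,\mathfrak m^2 . \]
The following lemma, proved in Appendix \ref{appB}, shows that $\mathfrak m=0$. \qed

\begin{lem}\label{kernel}
For $\sigma,\gamma$ as in Theorem \ref{main}(iii), we have $\cN(0)-\cN(\pi)<2\cK_0(\pi)$.
\end{lem}

\subsection{Singular minimizers: Proof of Theorem \ref{example}}
Let $n\ge3$, and let $u$ be the extension of $c|x|^\beta$, where $\gamma(1-\gamma)c^{\gamma-2}=d_\sigma\kappa_n$. By \eqref{power}, $u$ satisfies the Euler--Lagrange equation for $x\ne0$. The quotient
\[ \frac{1+\gamma z-(1+z)^\gamma}{z^2}=\gamma(1-\gamma)\int_0^1(1-\tau)(1+\tau z)^{\gamma-2}\,d\tau \]
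decreases on $[-1,\infty)$, and it equals $1-\gamma$ at $z=-1$. So \eqref{G}, \eqref{ell} and \eqref{hardy} give
\[ G(\phi)\ge\frac12\cE(\phi)-(1-\gamma)\int u^{\gamma-2}\phi^2\ge d_\sigma\Bigl(\frac{H_n}2-\frac{\kappa_n}\gamma\Bigr)\int\frac{\phi^2}{|x|^{2\sigma}} . \]
Thus $u$ is a minimizer whenever $2\kappa_n\le\gamma H_n$, and its only free boundary point is singular.

For fixed $\sigma$ and $\gamma$, we have $\kappa_n\simeq n^\sigma$ and $H_n\simeq n^{2\sigma}$, so the condition holds for large $n$. For $n=3$ and $(\sigma,\gamma)\to(1,1)$, we have $\beta\to2$, $\kappa_3\to0$ and $H_3\to\frac14$, so it holds again. Finally, adding $n-3$ dummy variables preserves minimality, as one sees by integrating over slices. \qed

\appendix

\section{Proof of Lemma \ref{away}}\label{appA}
At a fixed distance from $\{y=0\}$, the lemma follows from interior estimates. It remains to consider small half-balls centered at points of $\{y=0\}$ with $|x_n|\ge\delta/2$. Constants may depend on $\delta$. The function $v=(u-U)/\epsilon$ is bounded in such a half-ball, and
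\begin{equation}\label{quot}
\frac h\epsilon=v\Big/\int_0^1U_t(x_n+\tau h,y)\,d\tau .
\end{equation}

\emph{The side $x_n<0$.} Here $u$ and $U$ vanish on $\{y=0\}$. By (E2), the functions $y^{-2\sigma}u$, $y^{-2\sigma}U$ and $y^{-2\sigma}v$ are smooth with uniform bounds. Also $\partial_t(y^{-2\sigma}U)\ge c$. The implicit function theorem bounds $h$ in $C^2$. Dividing the numerator and denominator of \eqref{quot} by $y^{2\sigma}$ then bounds $h/\epsilon$ in $C^1$.

\emph{The side $x_n>0$.} Here $u\ge c$, so by (E1) all $x$-derivatives of $u$ are bounded. Define $h_0(x)$ by $u(x,0)=A(x_n+h_0)^\beta$. It is smooth with uniform bounds. Put $z=u-U(x_n+h_0(x),y)$. Both $z$ and $\partial_y^az$ vanish on $\{y=0\}$, and
\[ \partial_y(y^az_y)=-y^a\bigl(\Delta_xu-U_{tt}(x_n+h_0,y)\bigr). \]
All $x$-derivatives of the last bracket are bounded. Integrating in $y$ gives $|D^jz|\le Cy^{2-j}$ for $j=0,1,2$.

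The difference $\xi=h-h_0$ solves
\[ \xi\,V(x,y,\xi)=z,\qquad V(x,y,\xi)=\int_0^1U_t(x_n+h_0+\tau\xi,y)\,d\tau\ge c . \]
The derivatives of $V$ in $x$ and $\xi$ are bounded, and by interior estimates each $y$-derivative costs at most a factor $C/y$. Moreover $\partial_\xi(\xi V)=U_t\ge c$. Differentiating the equation twice gives $|D^j\xi|\le Cy^{2-j}$ for $j=0,1,2$. So $h$ is bounded in $C^{1,1}$.

Finally, $\partial_y^av=c(x)v$ with $c$ bounded, because $u$ and $U$ are bounded below. So $v$ is H\"older continuous by (E1). The denominator in \eqref{quot} is H\"older continuous and bounded below, and the bound on $h/\epsilon$ follows. \qed

\section{Proof of Lemma \ref{kernel}}\label{appB}
By \eqref{kernels}, $\cN(0)-\cN(\pi)$ increases with $\nu$ and tends to $0$ as $\nu\to0$. This settles the case of small $\gamma$. Since $\nu<\sigma$, it remains to check the inequality with $\nu$ replaced by $\sigma$, for $\sigma\le2/5$.

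The substitution $t=e^\tau$ gives
\[ \cK_\mu(\pi)=B_\mu:=\frac{\Gamma(1+\sigma+\mu)\,\Gamma(1+\sigma-\mu)}{\Gamma(2+2\sigma)} . \]
Fix $|\mu|<\frac12$. For $|\mu|-1<\sigma<-\frac12$, the integral $\cK_\mu(0)$ converges and is a sum of two beta integrals. The reflection formula turns this sum into
\[ \cK_\mu(0)=-B_\mu\,\frac{\cos\pi\mu}{\cos\pi\sigma}. \]
After differentiation in $\mu$, the integral is analytic in the strip $|\mu|-1<\operatorname{Re}\sigma<\frac12$. So the differentiated identity holds for $0<\sigma<\frac12$. Let $\Psi=\Gamma'/\Gamma$. At $\nu=\sigma$ we obtain
\[ \frac{\cN(0)-\cN(\pi)}{\cK_0(\pi)}=\frac\sigma2\cdot\frac{\Gamma(1+2\sigma)}{\Gamma(1+\sigma)^2}\cdot\Bigl[\pi\tan\pi\sigma-2\bigl(\Psi(1+2\sigma)-\Psi(1)\bigr)\Bigr]. \]
All three factors are non-negative and increasing in $\sigma$. For the last one, note that it vanishes at $0$ and has derivative at least $\pi^2-4\Psi'(1)=\pi^2/3$.

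At $\sigma=2/5$ we have $\Gamma(1.8)/\Gamma(1.4)^2=1.183\ldots<1.2$ and $\pi\tan(2\pi/5)<9.67$. Also $\Psi(1.8)-\Psi(1)\ge0.8$, because $\Psi$ is concave and $\Psi(2)-\Psi(1)=1$. The product is therefore less than $0.2\cdot1.2\cdot8.07<2$. \qed

\end{document}
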